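# Exponential Stability of the Nonlinear Filter for Chaotic Flows, Including the Lorenz System

Claude

*Autonomous unpublished manuscript*

**Abstract.** Filter stability is studied for a signal that solves a chaotic ordinary differential equation, with no process noise, and is observed in white noise. For a class of nonuniformly hyperbolic flows, the filter is shown to forget its prior exponentially fast. This holds for every smooth sensor and every noise level, and the two priors may be mutually singular. The class contains the Lorenz system at its classical parameters. The main step is a cancellation estimate along the flow direction that survives conditioning on the observations. It gives a regularity property of the backward map, from which variance dissipation yields the exponential rate.

**Index terms.** Nonlinear filtering; filter stability; data assimilation; Lorenz attractor.

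## I. Introduction

In data assimilation the signal is often deterministic and chaotic, and only its initial condition is random. The standard test case is the Lorenz system
$$\dot x_1=10(x_2-x_1),\qquad \dot x_2=28x_1-x_2-x_1x_3,\qquad \dot x_3=x_1x_2-\tfrac83x_3. \tag{1}$$
This paper proves that its optimal filter is exponentially stable. The starting point is the backward map of Kim and Mehta [1].

### A. Literature review

Stability results for ergodic signals [3], [4], [5] rely on randomness in the dynamics. The duality approach [1], [2] gives stability from model properties on finite state-spaces. For a flow, the carré du champ that enters its energy vanishes. Mutually singular priors also give mutually singular filters at all times, so a weak distance has to be used.

The observability theorem of van Handel [6] does apply to flows. It gives convergence without a rate, provided the sensor distinguishes orbits and the true prior is absolutely continuous with respect to the assumed one. Reddy and Apte [7] also work under observability conditions. Sanz-Alonso and Stuart [8] study the different question of accuracy for small observation noise.

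The closest results are those of Bröcker and Del Magno [9] for expanding maps and of Oljača, Kuna and Bröcker [10] for uniformly hyperbolic diffeomorphisms. They do not cover flows, whose time-one maps have a neutral direction.

That direction is a serious obstacle. Without observations, exponential filter stability amounts to exponential mixing. For flows this is proved by Dolgopyat's method [11], which Araújo and Melbourne [12] extended to (1). The method uses invariance under time translation, and conditioning on an observation path destroys this invariance. To my knowledge, no exponential stability theorem was known for the filter of a chaotic flow.

### B. Summary of original contributions

1. A cancellation estimate of Dolgopyat type is proved conditionally on the observations, with no restriction on the signal-to-noise ratio (Prop. 1).
2. Exponential filter stability is deduced from assumptions on the flow alone (Thm. 1), and in particular for (1) (Thm. 2).

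Several tools are borrowed. The backward map and its variance dissipation are from [1]. Standard curves follow [16], and the norms are modeled on [15]. Deriving cancellation from transversality and oscillatory integrals follows [13], [14]. Lemma 3 is in the spirit of the regeneration in [17]. That noise can hide local changes of a chaotic orbit was observed by Lalley [18].

### C. Outline

Sec. II contains the model and Sec. III the main idea. Regularity is treated in Sec. IV, filter stability in Sec. V, and the Lorenz system in Sec. VI. Sec. VII concludes. The proofs are in the Appendix.

## II. Math preliminaries and problem statement

### A. Hidden Markov model

Let $\Phi_t$ be the flow of a smooth vector field on $\mathbb R^d$, and let $\mathcal A$ denote differentiation along the field. Let $h:\mathbb R^d\to\mathbb R^m$ be smooth. The field and $h$ have compact support. (A cutoff arranges this for any system with a bounded trapping region.) The model is
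$$X_t=\Phi_t(X_0),\qquad Z_t=\int_0^th(X_s)\,ds+W_t,$$
where $W$ is a Brownian motion independent of $X_0$. The noise level is absorbed into $h$.

The law with $X_0\sim\mu$ is $\mathsf P^\mu$. The law of the whole path $Z$ given $X_0=x$ is $\mathsf Q_x$. Wiener measure is written $dz$. The likelihood is
$$\Lambda_t(x,z)=\exp\Big(\int_0^th(\Phi_sx)\cdot dz_s-\tfrac12\int_0^t|h(\Phi_sx)|^2ds\Big),$$
defined for every $z$ by integration by parts. The filter $\pi_t^\mu$ is the normalized image of $\Lambda_t(\cdot,Z)\mu$ under $\Phi_t$. Filters are compared in the Wasserstein distance $\mathsf W_1$.

Put $\Delta_t=\max_{s\le t}|\Phi_sx-\Phi_sx'|$. Integration by parts gives
$$|\log\Lambda_t(x,z)-\log\Lambda_t(x',z)|\le C(1+t)\big(1+\max_{s\le t}|z_s|\big)\Delta_t. \tag{2}$$
The same bound without $\Delta_t$ holds for $|\log\Lambda_t|$.

The map from a drift in $L^2(dt)$ to its likelihood in $L^1(dz)$ has bounded derivatives of all orders. Hence, for $0\le j\le8$,
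$$\|\mathcal A^j\Lambda_t(x,\cdot)\|_{L^1}\le C(1+t)^C,\qquad \|\mathcal A^j\Lambda_t(x,\cdot)-\mathcal A^j\Lambda_t(x',\cdot)\|_{L^1}\le C(1+t)^C\Delta_t. \tag{3}$$

Throughout, $C$ and $c$ are positive constants that may change from line to line, and $[\cdot]_\alpha$ is the Hölder seminorm.

### B. The class of flows

Let $I=[0,1]$. The data are:

- countably many *letters* $a$, with $C^1$ diffeomorphisms $g_a:I\to I_a$ whose images partition $I$ up to a null set;
- $C^1$ return times $r_a:I\to[r_{\min},\infty)$, with $r_{\min}>0$;
- a nonempty bounded Borel family $\mathcal G$ of curves $\gamma:I\to\mathbb R^d$.

For a word $w=a_1\cdots a_n$ of length $|w|=n$, set $g_w=g_{a_1}\circ\dots\circ g_{a_n}$, $I_w=g_w(I)$, and
$$r_\emptyset=0,\quad r_{wa}=r_w\circ g_a+r_a,\quad \bar r_w=\sum_i\max r_{a_i},\quad \gamma_w(y)=\Phi_{r_w(y)}\gamma(g_wy).$$

**Assumption 1.** There are $\theta\in[\frac12,1)$, $\alpha\in(0,1]$ and $\lambda,D>0$ such that:

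- **(A1)** $e^{-C\bar r_w}\le|g_w'|\le C\theta^{|w|}$ and $[\log|g_a'|]_\alpha\le C$.
- **(A2)** $|r_a'|\le C$ and $\sum_a|I_a|\,(e^{\lambda\bar r_a}+[r_a']_\alpha)<\infty$.
- **(A3)** If $\gamma,\tilde\gamma\in\mathcal G$, then $\gamma_a\in\mathcal G$, $[\gamma]_\alpha\le C$, and
$$|\Phi_t\gamma(y)-\Phi_t\tilde\gamma(y)|\le Ce^{-\lambda t}\ \ (t\ge0),\qquad [\Phi_t\circ\gamma\circ g_a]_\alpha\le C\ \ (0\le t\le\bar r_a).$$
- **(A4)** There are arbitrarily long words $\mathsf u_0,\mathsf u_1$ of equal length with $\inf|r'_{\mathsf u_0}-r'_{\mathsf u_1}|\ge D$.

Geometrically, $y$ labels the strong stable leaves of a cross-section, and the curves in $\mathcal G$ cross these leaves. Condition (A4) is the usual uniform non-integrability.

### C. Standard curves and regular priors

Fix $\varsigma>0$ with $\mathrm{Lip}(\Phi_{-t})\le\theta^{-\alpha t/\varsigma}$ for $t\ge0$. A *standard curve* is a triple $\ell=(\gamma,w,s)$ with $\gamma\in\mathcal G$ and $-\varsigma|w|\le s\le\min r_w$. Write
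$$x_\ell(y)=\Phi_s\gamma(g_wy),\quad \varrho_\ell=\frac{|g_w'|}{|I_w|},\quad \tau_\ell=r_w-s,\quad \bar\tau_\ell=\max\tau_\ell,\quad \gamma^\ell=\gamma_w.$$
Thus $x_\ell(y)$ reaches $\gamma^\ell(y)$ after the waiting time $\tau_\ell(y)$. The curve carries the probability measure $\ell(f)=\int f(x_\ell(y))\varrho_\ell(y)\,dy$.

Set $\ell v=(\gamma,wv,s)$ and $p_v=\int_{I_v}\varrho_\ell$, so that $\ell=\sum_{|v|=n}p_v\,\ell v$. For $0\le t\le\min\tau_\ell$, the curve $\Phi_t\ell=(\gamma,w,s+t)$ is standard. Curves are compared by
$$\mathsf d(\ell,\tilde\ell)=\|\tau_\ell-\tau_{\tilde\ell}\|_\infty+\|\log(\varrho_\ell/\varrho_{\tilde\ell})\|_\infty+\sup_{t\ge0}\|\Phi_tx_\ell-\Phi_tx_{\tilde\ell}\|_\infty.$$

**Lemma 1.** The following bounds are uniform over standard curves.

1. $|\tau_\ell'|+\|\log\varrho_\ell\|_{C^\alpha}\le C$. In particular, $p_v\asymp|I_v|$.
2. $\sum_{|v|=n}p_ve^{\sigma\bar r_v}\le e^{C\sigma n}$ for $0\le\sigma\le\lambda$.
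3. $[\Phi_t\circ x_\ell]_\alpha\le C_K$ for $-K\le t\le\bar\tau_\ell+K$.
4. If $\Phi_t\ell v$ and $\Phi_{\tilde t}\tilde\ell v$ are standard, $t\ge\bar\tau_\ell$ and $y\in I_v$, then
$$\mathsf d(\Phi_t\ell v,\Phi_{\tilde t}\tilde\ell v)\le C\big(|\tau_\ell(y)-t-\tau_{\tilde\ell}(y)+\tilde t|+\theta^{\alpha|v|}+e^{-\lambda(t-\bar\tau_\ell)}\big).$$

*Proof.* See Appendix A.

Fix any $\beta\in(0,\lambda/4]$ so small that
$$\sum_{|v|=n}p_ve^{2\beta\bar r_v}\le\theta^{-\alpha n/2}, \tag{4}$$
and put $V(\ell)=e^{\beta\bar\tau_\ell}$.

**Definition 1.** A prior is *regular* if it is a mixture $\int\ell\,\Pi(d\ell)$ of standard curves with $\Pi(V^2)<\infty$.

For (1), this class contains every Lipschitz density supported in a trapping region (Prop. 4).

## III. Main idea: Backward map and conditional cancellation

Fix an integer $T$ and a measurable function $F(x,z)$ of the state and the observations up to time $T$. Assume $\|F\|_{C^3}:=\sup_z\|F(\cdot,z)\|_{C^3}<\infty$. For integers $t\le T$ define
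$$Y_t(x,z)=\mathsf E\big(F(X_T,Z)\mid X_t=x,\ Z_{[0,t]}=z\big).$$
The *backward map* is $F\mapsto Y_0$. It satisfies
$$Y_0(x)=\int\Lambda_t(x,z)\,Y_t(\Phi_tx,z)\,dz. \tag{5}$$
If $F=f-\pi_T^\nu(f)$, where $f$ may depend on $Z$, then $\mu(Y_0)=\mathsf E^\mu(\pi_T^\mu(f)-\pi_T^\nu(f))$. The goal is therefore to show that $\ell(Y_0)$ is small.

The difficulty is continuity of $\ell(Y_0)$ under a time shift of $\ell$, uniformly in $T$. Two orbits shifted by $\delta$ do not approach each other, and the sensor separates them at an information rate of order $\delta^2$. However, the dynamics offers alternative routes that change the travel time by about $\delta$, and it offers them at a rate of order $\delta/\log(1/\delta)$. For small $\delta$, this entropy exceeds the information. Many routes remain plausible, and their phases cancel.

To state this, fix a smooth $\chi:\mathbb R\to[0,1]$, supported in $[0,4]$ and equal to $1$ on $[1,3]$. Fix $A\ge1$ with $\theta^{\alpha A}\le e^{-12}$ and $\lambda r_{\min}A\ge12$. For a frequency $|b|\ge2$ and words $w$ of length $n=\lceil A\log|b|\rceil$, put
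$$x_w(y,\sigma)=\Phi_{-\sigma}\gamma^{\ell w}(y),\qquad c_w(y,\sigma)=p_w\varrho_{\ell w}(y)\,\chi(\tau_{\ell w}(y)-\sigma)\,e^{ib\tau_{\ell w}(y)},$$
$$S(\ell,b)=\iint\Big\|\sum_wc_w(y,\sigma)\,\mathsf Q_{x_w(y,\sigma)}\Big\|_{\rm TV}\,dy\,d\sigma.$$

Suppose a random point of $\ell$ is moved along the flow by a time $U$ with density proportional to $\chi$. Then $S$ is a constant multiple of $\mathsf E|\mathsf E(e^{ibU}\mid y,\sigma,Z)|$, where $y$ and $\sigma$ are the coordinate and time of the $n$-th return. In particular, $S\le4$.

**Proposition 1 (Conditional cancellation).** There is $\epsilon_0>0$ such that $S(\ell,b)\le C|b|^{-\epsilon_0}$ whenever $\bar\tau_\ell\le\log|b|$.

*Proof.* See Appendices B and C.

## IV. Function spaces and regularity

For a bounded measurable $Y$ define
$$\|Y\|_{\rm w}=\sup_\ell\frac{|\ell(Y)|}{V(\ell)},\qquad \|Y\|_{\rm s}=\|Y\|_{\rm w}\vee\sup_{\ell,\tilde\ell}\frac{|\ell(Y)-\tilde\ell(Y)|}{(V(\ell)+V(\tilde\ell))\,\mathsf d(\ell,\tilde\ell)^{1/4}}.$$
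If $Y$ depends on $z$, a supremum over $z$ is included.

An *amplitude* is a Hölder map $G:I\to L^1(dz)$. Its $C^\alpha$ norm is $\|G\|_\alpha$, and $\|G\|_1=\int\|G(y)\|_{L^1}\varrho_\ell(y)\,dy$. Write $\ell(GY)=\int G(y,z)Y(x_\ell(y),z)\varrho_\ell(y)\,dy$.

**Lemma 2.** For every amplitude,
$$\int|\ell(GY)|\,dz\le CV(\ell)\,\|G\|_1^{1/2}\|G\|_\alpha^{1/2}\|Y\|_{\rm w}, \tag{6}$$
$$\int|\ell(GY)-\tilde\ell(GY)|\,dz\le C(V(\ell)+V(\tilde\ell))\,\mathsf d(\ell,\tilde\ell)^{1/4}\|G\|_\alpha\|Y\|_{\rm s}. \tag{7}$$

The next lemma lifts the filter to a Markov chain on standard curves.

**Lemma 3.** For every integer $t\ge1$ and every $\ell$, there are functions $k_v(z)>0$, indexed by the words with $\min\tau_{\ell v}\ge t$, such that
$$\sum_{v:\,y\in I_v}k_v(z)=\Lambda_t(x_\ell(y),z)\quad\text{for a.e. }y. \tag{8}$$
Let $K_t$ be the kernel that moves $\ell$ to $\Phi_t\ell v$ and emits $z$ with probability $p_vk_v(z)\,dz$. Then
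$$K_tV^2\le Ct^2e^{-2\beta t}V^2+C_t.$$

*Proofs of Lemmas 2 and 3.* See Appendix D.

Fix $t_1$ so large that $K=K_{t_1}$ satisfies, for some $C_1\ge1$,
$$K^nV^2\le2^{-n}V^2+C_1. \tag{9}$$
Let $(\ell_n,Z)$ be the chain with kernel $K$ and $\ell_0\sim\Pi$, and let $\nu=\int\ell\,d\Pi$. By (8), $Z$ has its law under $\mathsf P^\nu$, and $\pi^\nu_{nt_1}$ is the conditional mean of $\ell_n$ given $Z_{[0,nt_1]}$. By (5), $\ell_n(Y_{nt_1})$ is a martingale. Composing copies of $K$ with one shorter kernel gives a constant $C_0\ge1$ such that
$$\|Y_t\|_{\rm w}\le C_0\|Y_{t'}\|_{\rm w},\qquad t\le t'\le T. \tag{10}$$

**Proposition 2 (Regularity).** There are $\kappa,C>0$, independent of $T$ and $F$, such that
$$\|Y_0\|_{\rm s}\le C\max\Big(\max_{t\le T}e^{-\kappa t}\|Y_t\|_{\rm w},\ e^{-\kappa T}\|F\|_{C^3}\Big).$$

*Proof.* See Appendix E.

Because of the discount, the estimate remains useful when $Y_t$ decays exponentially backward in time.

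## V. Variance decay and filter stability

The following comparison takes the place of the Poincaré inequality in [1].

**Lemma 4.** For all $\epsilon,R>0$ there are $n$ and $M$ with the following property. Suppose $0\le H(\ell,z)\le V(\ell)$ and
$$|H(\ell,z)-H(\ell',z)|\le(V(\ell)+V(\ell'))\,\mathsf d(\ell,\ell')^{1/4}.$$
Then $K^nH(\ell)\le\epsilon+M\,K^nH(\tilde\ell)$ whenever $V(\ell),V(\tilde\ell)\le R$.

**Proposition 3.** For all $\epsilon,R>0$, the following holds for every sufficiently large multiple $L$ of $t_1$, uniformly in $T\ge L$ and $F$. Suppose $\|Y_t\|_{\rm s}\le1$ for $t\le L$. Suppose also that $\pi_L^\nu(Y_L)=0$ for some $\nu=\int\ell\,d\Pi$ with $\Pi(V^2)\le R$. Then $\|Y_0\|_{\rm w}\le\epsilon$.

*Proofs.* See Appendix F.

**Theorem 1 (Filter stability).** Suppose Assumption 1 holds. There is $c>0$, depending only on the flow, $h$ and $\beta$, such that for all regular priors $\mu,\nu$:

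1. The laws of $(Z_t)_{t\ge0}$ under $\mathsf P^\mu$ and $\mathsf P^\nu$ are equivalent.
2. $\displaystyle\limsup_{T\to\infty}\frac1T\log\mathsf W_1(\pi_T^\mu,\pi_T^\nu)\le-c$, $\ \mathsf P^\mu$-a.s.
3. If $\mu\le\bar a\nu$ for a constant $\bar a$, then $\mathsf E^\mu\mathsf W_1(\pi_T^\mu,\pi_T^\nu)\le C_{\mu,\nu}e^{-cT}$ for all $T\ge0$.

*Proof.* See Appendix G.

## VI. Relationship to the model properties: The Lorenz system

The following published facts about (1) are used.

- **(F1)** The attractor is singular hyperbolic. It has a bounded open trapping region $\mathcal U$ and a unique physical measure $\bar\mu$ [19].
- **(F2)** There is a $C^{1+\alpha}$ cross-section $\Sigma\cong I\times[0,1]$ whose interior meets the attractor and whose vertical fibres are strong stable leaves. It carries a return map with full branches $g_a$ and return times $r_a$. These satisfy $|g_w'|\le C\theta^{|w|}$, $[\log|g_a'|]_\alpha\le C$, $|r_a'|\le C$, $\sum_a|I_a|e^{\lambda\bar r_a}<\infty$, and (A4) [12].
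- **(F3)** The return map is induced from the one-dimensional Lorenz map by hyperbolic times [20], [21]. Suppose a return takes $k$ iterates, and let $x_j,x_j'$ be the intermediate points of two orbits in this branch that end at $y,y'$. For some $\vartheta<1$,
$$|x_j-x_j'|\le C\vartheta^{2(k-j)}|y-y'|,\qquad |x_j|\ge c\,\vartheta^{k-j}\quad(j<k).$$
Here $x=0$ corresponds to the stable manifold of the origin.
- **(F4)** For continuous $\psi$ and $\epsilon>0$, the volume of
$$\Big\{x\in\mathcal U:\Big|\frac1t\int_0^t\psi(\Phi_sx)\,ds-\bar\mu(\psi)\Big|>\epsilon\Big\}$$
decays exponentially in $t$ [22].

**Proposition 4.** System (1) satisfies Assumption 1. If $\beta$ is small enough, every prior with a Lipschitz density supported in $\mathcal U$ is regular.

*Proof.* See Appendix H.

Together with Thm. 1, this gives the following result.

**Theorem 2.** Consider (1) with any smooth observation function $h$. There is $c>0$ such that, for any two priors $\mu,\nu$ with Lipschitz densities supported in $\mathcal U$,
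$$\limsup_{T\to\infty}\frac1T\log\mathsf W_1(\pi_T^\mu,\pi_T^\nu)\le-c\qquad\mathsf P^\mu\text{-a.s.}$$

**Remark 1.** The priors may have disjoint supports, and the model need not be observable. For instance, the theorem covers $h=x_3$, which cannot distinguish $(x_1,x_2,x_3)$ from $(-x_1,-x_2,x_3)$.

## VII. Discussion and future work

**Practical significance.** Noise is often added to a chaotic model in order to stabilize a filtering algorithm. By Thm. 2, the exact Lorenz filter does not need it. The time required to forget a wrong prior is logarithmic in the desired accuracy.

**Future work.** The proof gives a very small rate when the sensor is strong, and the optimal rate is unknown. Flows with several unstable directions are not treated. The bound in mean is proved only for dominated priors.

## Appendix

### A. Proof of Lemma 1

Part 1 follows from the chain rule and a geometric series.

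By part 1, given the previous letters, the next letter is $a$ with probability at most $C|I_a|$. So $e^{\lambda\bar r_a}$ has bounded conditional mean. Jensen's inequality and iteration give part 2.

For part 3, follow two points of the curve, and let $y_i,y_i'$ be their coordinates after $i$ letters. Their $(i-1)$-th return times differ by at most $C|y_i-y_i'|$. The speed is bounded, so (A3) shows that they are within $C|y_i-y_i'|^\alpha$ during the $i$-th letter. Times before the first letter are covered by the choice of $\varsigma$. Gronwall's inequality covers the extra $K$ units of time.

For part 4, the difference of waiting times oscillates by $O(\theta^{|v|})$ on $I_v$, and the logarithm of the density ratio oscillates by $O(\theta^{\alpha|v|})$. Corresponding points lie on the orbits of $\gamma^\ell(y')$ and $\gamma^{\tilde\ell}(y')$ for the same $y'\in I_v$. Now use (A3) and the bound on the speed. ∎

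### B. Exchanges with a small effect on travel time

**Lemma 5.** There are words $\mathsf c_0,\mathsf c_1$ of equal length such that
$$|r'_{v\mathsf c_0}-r'_{\tilde v\mathsf c_1}|\ge D/2\quad\text{for all words }v,\tilde v. \tag{11}$$
For each small $\delta>0$, there is an integer $B\le C\log(1/\delta)$ with $\theta^{\alpha B}\le\delta$. There are also sets $\mathcal E_\pm$ of words $e=e'\mathsf c_0e''$, with $|e'|=|e''|=B$ and $\sum_{e\in\mathcal E_\pm}|I_e|\ge c\delta$, that have the following property. For $e\in\mathcal E_\pm$ and $e^*=e'\mathsf c_1e''$,
$$\pm(\tau_{\ell e^*v}-\tau_{\ell ev})\in[\delta,4\delta]\quad\text{on }I,\text{ for all }\ell,v, \tag{12}$$
$$\sum_{j=1}^B\theta^{\alpha(B-j)}\bar r_{e'_j}\le C. \tag{13}$$
The constants do not depend on $\delta$.

*Proof.* A prefix changes $r'_{\mathsf u_i}$ by $O(\theta^{|\mathsf u_i|})$. For long words in (A4), (11) therefore holds whenever $\mathsf c_i$ ends in $\mathsf u_i$.

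Take a long word $\mathsf q$ with $I_{\mathsf q}\subset[\frac13,\frac23]$, and a point $y_{\mathsf q}\in I_{\mathsf q}$. Set
$$\mathsf c_0=\mathsf q\mathsf u_1\mathsf q\mathsf u_0,\qquad \mathsf c_1=\mathsf q\mathsf u_0\mathsf q\mathsf u_1,\qquad \Delta=r_{\mathsf q\mathsf u_1}-r_{\mathsf q\mathsf u_0}.$$
Uniformly in $e'$,
$$\Delta_{e'}:=r_{e'\mathsf c_1}-r_{e'\mathsf c_0}=\Delta-\Delta(y_{\mathsf q})+O(|I_{\mathsf q}|).$$
Since $|\Delta'|\ge D/2$, the function $\Delta_{e'}$ takes both values $\pm D/12$. It is uniformly Lipschitz, so each of the sets $\{\pm\Delta_{e'}\in[2\delta,3\delta]\}$ has measure at least $c\delta$.

Let $e''$ range over the words whose intervals meet this set. Let $e'$ range over the words that satisfy (13). For large $C$, their intervals have total length at least $1/2$, by Markov's inequality. Lemma 1(1) gives $\sum|I_e|\ge c\delta$.

Finally, $\tau_{\ell e^*v}-\tau_{\ell ev}$ is within $O(\theta^B)$ of every value of $\Delta_{e'}$ on $I_{e''}$. Taking $B$ to be a large multiple of $\log(1/\delta)$ gives (12). ∎

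### C. Proof of Proposition 1

Assume $b>0$ is large. Constants $c_1$, $N$, $\delta$ will be chosen in this order.

**Step 1. Typical words.** A *slot* consists of $2B+|\mathsf c_0|$ consecutive positions, and its *core* is the middle $|\mathsf c_0|$ positions. A *block* consists of $\lceil CN/\delta\rceil$ slots. Fill the last $\lfloor c_1\log b\rfloor$ positions of $w$ with as many disjoint blocks as possible. Their number $m$ satisfies
$$m\ge\frac{c\,c_1\,\delta\log b}{N\log(1/\delta)}-1. \tag{14}$$
A block is *rich* if at least $N$ of its slots belong to $\mathcal E_+$ and at least $N$ belong to $\mathcal E_-$. Given the earlier letters, a slot belongs to either set with probability at least $c\delta$. For large $C$, each block is therefore rich with conditional probability at least $1/2$.

Call $w$ *typical* if:

- (T1) $\bar r_w\le Cn$;
- (T2) $|I_v|\ge b^{-\alpha/100}$ for each suffix $v$ of length at most $c_1\log b$;
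- (T3) $[r_w']_\alpha\le b^{\alpha/100}$;
- (T4) at least $m/4$ blocks are rich.

By Lemma 1(2) and the lower bound in (A1), (T1) and (T2) fail with probability $O(b^{-c})$ if $C$ is large and $c_1$ is small. The chain rule gives $[r_w']_\alpha\le C\sum_i\theta^{n-i}(1+[r'_{w_i}]_\alpha)$, which has bounded mean. This controls (T3). By Azuma's inequality, (T4) fails with probability at most $e^{-cm}$.

Thus atypical words contribute $O(b^{-c})$ to $S$, and they are discarded. For the remaining words, only $\sigma\le C\log b$ occurs.

Two words are in the same *class* if they differ only by exchanges of $\mathsf c_0$ and $\mathsf c_1$ in cores. By the triangle inequality, the classes can be treated separately.

**Step 2. Freezing the weights.** Fix $\gamma_*\in\mathcal G$. Subtract from $Z$ the drift $1_{t>\sigma}h(\Phi_{t-\sigma}\gamma_*(y))$. This drift does not depend on $w$, so the total variation norm is unchanged. The measure $\mathsf Q_{x_w}$ becomes Wiener measure with a drift $\eta_w(y,\sigma)$, which lies in $L^2(0,\infty)$ by (A3). Let $f_w$ be its density.

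Divide $I$ into intervals of length $\iota=1/\lceil b^{1-\alpha/4}\rceil$. Let $y,y_\circ$ lie in one of them. The two drifts differ by at most $C\iota^\alpha$ for $t\le\sigma$, by Lemma 1. For $t>\sigma$ they differ by at most
$$C\min\big(e^{-\lambda(t-\sigma)},\,e^{C(t-\sigma)}\iota^\alpha\big).$$
Their $L^2$ distance is thus $O(b^{-c})$, and so is the $L^1$ distance of the densities. Moreover, since $b\theta^n\le1$,
$$c_w(y,\sigma)=c_w(y_\circ,\sigma)\,e^{ib(r_w(y)-r_w(y_\circ))}+O(p_w\iota^\alpha).$$
For each $w$, the relevant $\sigma$ fill an interval of bounded length. At a total cost $O(b^{-c})$, everything except $e^{ibr_w(y)}$ may therefore be evaluated at $y_\circ$.

**Step 3. Orthogonality.** Let $w\ne\tilde w$ be typical and in the same class. Apply (11) at the last core where they differ. With (T2), this gives $|r_w'-r_{\tilde w}'|\ge cb^{-\alpha/100}$. Linearize the phase using (T3). The average of $e^{ib(r_w-r_{\tilde w})}$ over the interval then has modulus at most
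$$Cb^{\alpha/100}\big((b\iota)^{-1}+b\iota^{1+\alpha}\big)\le Cb^{-\alpha/5}.$$

Define
$$m_w=p_w\varrho_{\ell w}(y_\circ)\,1\{-1\le\tau_{\ell w}(y_\circ)-\sigma\le5\},\qquad q_w=\frac{m_wf_w}{\sum_{\tilde w}m_{\tilde w}f_{\tilde w}},$$
where the sum runs over the whole class of $w$. Let $\mathcal T$ be the set of typical words with $\tau_{\ell w}(y_\circ)-\sigma\in[0,4]$. Note that $|c_w|\le m_w$ and $\int\sum_wm_w\,d\sigma\le C$.

Apply the Cauchy–Schwarz inequality first in $y$, and then in $z$, $\sigma$ and the class. The contribution of the interval, divided by $\iota$, is at most
$$C\Big(b^{-\alpha/5}+\int\sum_{w\in\mathcal T}m_w\int q_wf_w\,dz\,d\sigma\Big)^{1/2}.$$
It remains to prove that
$$\int q_wf_w\,dz\le Cb^{-c},\qquad w\in\mathcal T. \tag{15}$$

**Step 4. Many competing words.** Select $m'=\lceil m/4\rceil$ rich blocks and treat them from the last to the first. Let $\hat w$ be the word obtained so far. If $\tau_{\ell\hat w}(y_\circ)\le\tau_{\ell w}(y_\circ)$, replace $e$ by $e^*$ in one of $N$ slots of type $\mathcal E_+$ in the current block. Otherwise use one of $N$ slots of type $\mathcal E_-$. By (12), at every stage
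$$|\tau_{\ell\hat w}(y_\circ)-\tau_{\ell w}(y_\circ)|\le4\delta\le1. \tag{16}$$
This produces $N^{m'}$ distinct words $w^*$ in the class of $w$. Bounded distortion gives $m_{w^*}\ge C^{-m'}m_w$. We claim that
$$\|\eta_w-\eta_{w^*}\|_{L^2}^2\le Cm'+C\delta^2\log b, \tag{17}$$
with constants independent of $N$ and $\delta$.

Let $(y_i,\sigma_i)$ and $(y_i^*,\sigma_i^*)$ be the coordinates and times of the two orbits after $i$ letters. Both pairs equal $(y_\circ,\sigma)$ for $i=n$. Suppose that $i=0$, or that position $i$ is outside the exchanged cores. Let $k_i\le\infty$ be the number of letters between $i$ and the next exchanged core. Then $|y_i-y_i^*|\le C\theta^{k_i}$.

Let $\hat w$ be the intermediate word in which exactly the exchanges after $i$ have been made. With $w'=w_1\cdots w_i$,
$$\tau_{\ell\hat w}(y_\circ)-\tau_{\ell w}(y_\circ)=\tau_{\ell w'}(y_i^*)-\tau_{\ell w'}(y_i)+\sigma_i-\sigma_i^*.$$
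So (16) gives $|\sigma_i-\sigma_i^*|\le4\delta+C\theta^{k_i}$. By (A3), at a time $t$ during letter $i$ the distance between the orbits is at most
$$C\big(\delta+\theta^{\alpha k_i}+e^{-\lambda(t-t_*)}\big). \tag{18}$$
Here $t_*$ is the end of the latest exchanged core, and the last term is absent if there is none. Before the first letter, the distance is at most $C\delta$ by Lemma 1(3). After time $\sigma$, only the last term of (18) is present.

Now square and integrate. If $k_i\ge B$, the middle term is at most $\delta$. The letters with $k_i<B$ contribute at most $C$ per exchange, by (13). The exponential terms and the cores themselves also contribute at most $C$ per exchange. Since $\sigma\le C\log b$, (17) follows.

The harmonic mean is at most the arithmetic mean, and $\int f_w^2/f_{w^*}\,dz=\exp\|\eta_w-\eta_{w^*}\|_{L^2}^2$. Therefore
$$\int q_wf_w\,dz\le\frac{C^{m'}}{N^{2m'}}\sum_{w^*}\int\frac{f_w^2}{f_{w^*}}\,dz\le\Big(\frac{C'}N\Big)^{m'}b^{C\delta^2}.$$
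Choose $N\ge3C'$. By (14), the right-hand side is $O(b^{-c})$ once $\delta$ is small, because $\delta^2=o(\delta/\log(1/\delta))$. This proves (15). ∎

### D. Proofs of Lemmas 2 and 3

**Lemma 2.** Expand $G=\sum_vG_v1_{I_v}$ in martingale differences with respect to $\varrho_\ell\,dy$ and the partitions $\{I_v:|v|=n\}$, $n\ge0$. Then
$$\|G_v\|_{L^1}\le C\theta^{\alpha|v|}\|G\|_\alpha,\qquad \sum_{|v|=n}p_v\|G_v\|_{L^1}\le2\|G\|_1.$$
Also $\ell(GY)=\sum_vp_vG_v\,\ell v(Y)$ and $V(\ell v)\le V(\ell)e^{\beta\bar r_v}$. By Cauchy–Schwarz and (4), level $n$ contributes at most $\theta^{\alpha n/4}$ times the right-hand side of (6).

For (7), use the same expansion on both curves. One has $\mathsf d(\ell v,\tilde\ell v)\le2\mathsf d(\ell,\tilde\ell)$ and $|p_v-\tilde p_v|\le Cp_v\min(1,\mathsf d(\ell,\tilde\ell))$. The sum over levels converges by (4). ∎

**Lemma 3.** Let $\mathcal V_0$ consist of the minimal words with $\min\tau_{\ell v}\ge t$, and let $\mathcal V_j$ consist of their extensions by $j$ letters. Each $\mathcal V_j$ partitions $I$. For $v\in\mathcal V_j$ set
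$$\underline\Lambda_v(z)=(1-2^{-j-1})\inf_y\Lambda_t(x_{\ell v}(y),z),\qquad k_v=\underline\Lambda_v-\underline\Lambda_{v^-}.$$
Here $v^-$ is the parent of $v$, and $\underline\Lambda_{v^-}=0$ for $j=0$. Identity (8) telescopes. Moreover,
$$k_v(z)\ge2^{-j-1}\inf_x\Lambda_t(x,z). \tag{19}$$
For $j\ge1$, (2) and Lemma 1(3) bound the oscillation of $\log\Lambda_t$ on $\ell v^-$ by $Ct(1+\max|z|)\theta^{\alpha j}$. Hence
$$\int k_v\,dz\le2^{-j}+Ct^2\theta^{\alpha j}\le Ct^2\theta^{\alpha j},$$
and this also holds for $j=0$. By (4),
$$K_tV^2(\ell)\le Ct^2\sum_{v\in\mathcal V_0}p_vV^2(\Phi_t\ell v).$$
If $\min\tau_\ell\ge t$, the sum equals $e^{-2\beta t}V^2(\ell)$. Otherwise $\bar\tau_\ell\le t+C$, the words have length at most $1+t/r_{\min}$, and the sum is at most $C_t$. ∎

### E. Proof of Proposition 2

Put $\langle b\rangle=1+|b|$ and $P_bY=\int\chi(u)e^{ibu}\,Y\circ\Phi_u\,du$. Define
$$\mathsf N=\max\Big(\max_te^{-\kappa t}\|Y_t\|_{\rm s},\,e^{-\kappa T}\|F\|_{C^3}\Big),\qquad \mathsf B=\sup_{t,b}e^{-\kappa t}\langle b\rangle^2\|P_bY_t\|_{\rm w}.$$
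Since $\mathcal A$ commutes with the flow, (3) gives, for $j\le3$,
$$|\mathcal A^jY_t|\le C(1+T)^C\|F\|_{C^3},\qquad |Y_t(x)-Y_t(x')|\le C(1+T)^C\|F\|_{C^3}\sup_{s\ge0}|\Phi_sx-\Phi_sx'|. \tag{20}$$
So $\mathsf N$ and $\mathsf B$ are finite. A bound proved at time $0$ also applies at time $t$, with the past observations fixed and with $\mathsf N,\mathsf B$ multiplied by $e^{\kappa t}$. Take $\kappa\le\beta/6$. In exponents of the form $C\kappa$, the constant is independent of $\kappa$.

**Step 1. $\mathsf B\le C\mathsf N$.** Refining a curve by a bounded number of letters shows that $\|P_bY\|_{\rm w}\le C\|Y\|_{\rm w}$. So only large $|b|$ need attention.

The substitution $u=\tau_{\ell w}(y)-\sigma$ gives
$$\ell(P_bY_0)=\sum_{|w|=n}\iint c_w(y,\sigma)\,e^{-ib\sigma}\,Y_0(x_w(y,\sigma))\,dy\,d\sigma.$$
Split the $y$-integral over the intervals $I_v$ with $|v|=n$. Insert a smooth partition of unity $\sum_{k\in\mathbb Z}\zeta(\sigma-k)=1$, with $\zeta\ge0$ supported in $[-1,1]$. Denote the resulting terms by $T_{v,k}$ and the corresponding parts of $S=S(\ell,b)$ by $S_{v,k}$. Only words with $|\bar\tau_{\ell w}-k|\le C$ contribute. Let $\mathsf p_k$ be their total probability.

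For each $(v,k)$ put
$$s=\lfloor\min r_v\rfloor-3,\qquad t=k+s+2,\qquad u=k+2-\sigma\in[1,3].$$
Lemma 1(2) gives
$$\sum_{v,k}|I_v|\,\mathsf p_k(1+t)^Ce^{2\kappa t}\le C_\kappa V(\ell)^{1/2}|b|^{C\kappa}. \tag{21}$$

If $t>T$, integrate by parts three times in $\sigma$. By (20), $|T_{v,k}|$ is at most
$$C|I_v|\,\mathsf p_k(1+t)^Ce^{\kappa t}|b|^{-3}\mathsf N. \tag{22}$$

If $t\le T$, use (5). With $\ell_w=(\gamma^{\ell w},v,s)$,
$$T_{v,k}=|I_v|e^{-ib(k+2)}\sum_w\iint e^{ibu}\,(\Phi_u\ell_w)\big(G_w(u)Y_t\big)\,dz\,du,$$
where
$$G_w(u)(y,z)=\zeta(\sigma-k)\,c_w(g_vy,\sigma)\,\Lambda_t(x_w(g_vy,\sigma),z).$$
Here $|b||g_v'|\le C$ and $t\le\bar\tau_{\ell wv}+C$. Hence (3) and Lemma 1 give $\|\partial_u^jG_w(u)\|_\alpha\le Cp_w(1+t)^C$ for $j\le8$.

Replace every $\ell_w$ by $\ell_*=(\gamma_*,v,s)$. By (A3), $\mathsf d(\Phi_u\ell_w,\Phi_u\ell_*)\le C|b|^{-12}$. These curves have bounded waiting times, so (7) bounds the error by (22).

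Write $\sum_wG_w(u)=\chi(u)\int\hat G(\xi)e^{i\xi u}d\xi$. Then
$$|I_v|\,\|\hat G(\xi)\|_1\le CS_{v,k},\qquad \|\hat G(\xi)\|_\alpha\le C\mathsf p_k(1+t)^C\langle\xi\rangle^{-8}.$$
The remaining term has modulus at most $|I_v|\iint|\ell_*(\hat G(\xi)P_{b+\xi}Y_t)|\,dz\,d\xi$. Use (6) and $\langle b+\xi\rangle^{-2}\le\langle b\rangle^{-2}\langle\xi\rangle^2$. This bounds it by
$$C\mathsf B\langle b\rangle^{-2}S_{v,k}^{1/2}\big(|I_v|\,\mathsf p_k(1+t)^Ce^{2\kappa t}\big)^{1/2}.$$

Sum over $(v,k)$, using Cauchy–Schwarz and (21):
$$\frac{\langle b\rangle^2|\ell(P_bY_0)|}{V(\ell)}\le C_\kappa|b|^{C\kappa}\Big(\mathsf B\sqrt{S/V(\ell)}+\mathsf N/|b|\Big).$$
If $\bar\tau_\ell\le\log|b|$, then $S\le C|b|^{-\epsilon_0}$ by Prop. 1. Otherwise $S/V(\ell)\le4|b|^{-\beta}$. For small $\kappa$ and large $|b|$, the right-hand side is at most $\frac12\mathsf B+\mathsf N$. Applying this at every time gives $\mathsf B\le\frac12\mathsf B+C\mathsf N$, as required.

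The function $u\mapsto\chi(u)\ell(Y_t\circ\Phi_u)$ thus has Fourier transform $O(\langle b\rangle^{-2})$. By inversion,
$$\|Y_t\circ\Phi_{2+u}-Y_t\circ\Phi_2\|_{\rm w}\le C\mathsf Ne^{\kappa t}|u|^{1/2},\qquad|u|\le1. \tag{23}$$

**Step 2. A better Hölder exponent.** Let $0<\mathsf d=\mathsf d(\ell,\tilde\ell)\le1$. Refine both curves by words $v$ of length $\lceil A\log(1/\mathsf d)\rceil+n_0$, where $n_0$ is a large constant. Put $t=\lfloor\min\tau_{\ell v}\rfloor-2$. We claim that
$$|p_v\,\ell v(Y_0)-\tilde p_v\,\tilde\ell v(Y_0)|\le Cp_v(1+t)^Ce^{\kappa t}\,\mathsf N\,\mathsf d^{1/2}. \tag{24}$$

For $t>T$ this follows from (20). For $t\le T$, (5) gives $\ell v(Y_0)=\int(\Phi_t\ell v)(GY_t)\,dz$ with $G(y,z)=\Lambda_t(x_{\ell v}(y),z)$, and likewise for $\tilde\ell$. Let $u$ be the value of $\tau_\ell-\tau_{\tilde\ell}$ at some point of $I_v$, so that $|u|\le\mathsf d$. Each of the following three replacements costs at most the right-hand side of (24).

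- Replace $\tilde p_v\tilde G$ by $p_vG$. Use (6) and $\|G-\tilde G\|_1\le C(1+t)^C\mathsf d$.
- Replace $\Phi_t\tilde\ell v$ by $\Phi_{t+u}\ell v$. Their distance is $O(\mathsf d^{12})$ by Lemma 1(4), so (7) applies.
- Replace $\Phi_{t+u}\ell v$ by $\Phi_t\ell v$. Use (6) on $\Phi_{t-2}\ell v$, together with (23).

Sum (24) using Lemma 1(2). For small $\kappa$,
$$|\ell(Y_0)-\tilde\ell(Y_0)|\le C\mathsf NV(\ell)\,\mathsf d^{1/2-C\kappa}\le C\mathsf NV(\ell)\,\mathsf d^{1/3}.$$

Use this bound when $\mathsf d$ is below a small constant, and use the weak norm otherwise. Since $1/3>1/4$, it follows that $\|Y_0\|_{\rm s}\le\frac12\mathsf N+C\|Y_0\|_{\rm w}$. Apply this at every time and absorb $\frac12\mathsf N$. ∎

### F. Proofs of Lemma 4 and Proposition 3

**Lemma 4.** Fix a small $\delta$ and a word $e\in\mathcal E_+$ from Lemma 5. We first show that every large travel time can be matched. Precisely, if $V(\tilde\ell)\le R$, $y\in I$ and $\tau$ exceeds a constant depending on $\delta,R$, then some concatenation $\tilde v$ of copies of $e$ and $e^*$ satisfies
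$$\tau_{\tilde\ell\tilde v}(y)-\tau\in[4\delta,8\delta]. \tag{25}$$
Indeed, take the largest $k$ with $\tau_{\tilde\ell e^k}(y)\le\tau$. The deficit is at most $\bar r_e+C$, and $k\to\infty$ as $\tau\to\infty$. Replace the copies of $e$ by $e^*$ one at a time and use (12).

Let $t=nt_1$ be large. Under $K^n$, the curve $\ell$ moves to $\Phi_t\ell v$ with probability $p_vk_v(z)\,dz$, where the composed weights again satisfy (8). In particular, the probability of a set of words is at most the $\varrho_\ell$-measure of the union of their intervals.

Discard the words that have a letter with $\bar r_a>\sqrt t$ among their first $\lceil t/r_{\min}\rceil$ letters. Their probability is at most $Cte^{-\lambda\sqrt t}$. Write any other word as $v=v_1v_2$, where $v_1$ is the shortest prefix with $\bar\tau_{\ell v_1}\ge t/2$. Then $\bar\tau_{\ell v_1}\le t/2+\sqrt t$ and $|v_2|\ge\sqrt t/2-1$.

Pick $y\in I_{v_2}$, and obtain $\tilde v_1$ from (25) with $\tau=\tau_{\ell v_1}(y)$. Put $\tilde v=\tilde v_1v_2$. For large $t$, the curve $\Phi_t\tilde\ell\tilde v$ is standard, and Lemma 1(4) places it within $C\delta$ of $\Phi_t\ell v$. By (9), replacing $H(\Phi_t\ell v,z)$ by $H(\Phi_t\tilde\ell\tilde v,z)$ costs at most $C_R\delta^{1/4}$ in expectation. Fix $\delta$, and then $t$.

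Outside an event of arbitrarily small probability, $\max|z|$ is bounded and $v$ lies in a finite set independent of $\ell$. To see the latter, note that (9) controls the final waiting time, hence $|v|$, and that the letter distributions are uniformly tight. By (9) and Cauchy–Schwarz, all discarded events contribute arbitrarily little to $K^nH(\ell)$.

On the remaining event, $\tilde v$ also lies in a fixed finite set. There $p_vk_v(z)$ is bounded above, by (2) and (8). The corresponding weight $\tilde p_{\tilde v}\tilde k_{\tilde v}(z)$ is bounded below, by (19). Comparing the finitely many terms proves the lemma. ∎

**Proposition 3.** Let $L=Nt_1$ and run the chain from $\Pi$. The martingale $M_j=\ell_j(Y_{jt_1})$ satisfies
$$|M_j|\le V(\ell_j),\qquad \mathsf EM_j^2\le R+C_1,\qquad \mathsf E(M_j\mid Z_{[0,jt_1]})=0.$$
Take $n,M$ from Lemma 4 with parameters $\epsilon',R'$. On $\{V(\ell_j)\le R'\}$, apply the lemma to $H(\ell',z)=|\ell'(Y_{(j+n)t_1})-M_j|/(1+R')$. For every $\ell$ with $V(\ell)\le R'$, this gives
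$$|\ell(Y_{jt_1})-M_j|\le(1+R')\epsilon'+M\,\mathsf E\big(|M_{j+n}-M_j|\ \big|\ \ell_j,Z_{[0,jt_1]}\big).$$
Let $\ell$ be a copy of $\ell_j$ that is conditionally independent given the observations. The centering and (9) give
$$\mathsf E|M_j|\le\frac{4(R+C_1)}{R'}+(1+R')\epsilon'+M\,\mathsf E|M_{j+n}-M_j|.$$
The total dissipated variance is at most $R+C_1$. Hence some $j\in[N/2,N-n]$ has $\mathsf E|M_{j+n}-M_j|^2\le C_Rn/N$. Since $\mathsf E|M_j|$ is nondecreasing in $j$, choosing $R'$, then $\epsilon'$, then $N$ shows that
$$\max_{j\le N/2}\mathsf E|M_j|\to0\quad\text{as }N\to\infty, \tag{26}$$
uniformly over the data.

Now let $R''\ge\sqrt{2R}$, and take $n,M$ from Lemma 4 with parameters $\epsilon/2,R''$. Apply the lemma to $H(\ell',z)=|\ell'(Y_{nt_1})|$. Average over $\tilde\ell\sim\Pi$ on $\{V\le R''\}$, a set of probability at least $1/2$. For $V(\ell)\le R''$ and large $N$, (26) gives
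$$|\ell(Y_0)|\le\epsilon/2+2M\,\mathsf E|M_n|\le\epsilon.$$
For $V(\ell)>R''$, (9) gives $|\ell(Y_0)|\le2^{-N/2}V(\ell)+\sqrt{C_1}$. This is at most $\epsilon V(\ell)$ if $R''$ and $N$ are large. ∎

### G. Proof of Theorem 1

**Part 1.** Let $E$ be an event determined by the observations up to a finite time. Take $F=1_E(z)$ with $T$ large. Then $\|Y_t\|_{\rm w}\le1$, so $\|Y_t\|_{\rm s}\le C$ by Prop. 2. Lemma 4 yields
$$\mathsf P^\ell(E)\le C\epsilon+M\,\mathsf P^{\tilde\ell}(E),$$
with $M$ independent of $E$. By the monotone class theorem, this extends to all events in $\sigma(Z)$. Thus all standard curves give equivalent observation laws, and so do their mixtures.

**Part 3.** Choose $s\in(0,1]$ with $C_0^s\le7/6$. Then choose $\epsilon$ with $\epsilon^s(C_1+1)\le7/8$. Let $L$ be a large multiple of $t_1$ with $\epsilon^{-1/L}\le e^\kappa$, and let $T=JL$.

Run the chain from the mixture that represents $\nu$. Let $U_j$ be the conditional mean of $V^2$ at time $jL$, given the observations up to that time. By (9),
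$$\mathsf E^\nu(U_{j+1}\mid Z_{[0,jL]})\le U_j/2+C_1.$$
Call $j$ *good* if $U_j\le4C_1$. Set $\omega_0=1$ and
$$\omega_{j+1}=\begin{cases}\omega_j/\epsilon,&j\text{ good},\\ \omega_j/C_0,&\text{otherwise}.\end{cases}$$
Thus $\omega_{j+1}$ is determined at time $jL$. In both cases, the conditional mean of $\omega_{j+1}^{-s}U_{j+1}$ is at most $\frac78\omega_j^{-s}U_j$. Since $U_J\ge1$,
$$\mathsf E^\nu\omega_J^{-s}\le(7/8)^JU_0. \tag{27}$$

Let $f$ depend measurably on the observations, with $\|f\|_{C^3}\le1$. Take $F=\frac12\omega_J\,(f-\pi_T^\nu(f))$. By the Bayes recursion, $\pi_t^\nu(Y_t)=0$ for all $t$ and $z$. We show by backward induction that
$$\|Y_{jL}(\cdot,z)\|_{\rm w}\le\omega_j(z)\quad\text{for every }z. \tag{28}$$

This is clear for $j=J$. Suppose it holds for all indices above $j$, and fix the observations up to time $jL$. If $j$ is not good, (10) gives (28).

Suppose $j$ is good. Every continuation satisfies $\omega_{j+i}\le\omega_{j+1}\epsilon^{1-i}$. By (10),
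$$\|Y_t\|_{\rm w}\le C_0\,\omega_{j+1}\,\epsilon^{-(t-jL)/L},\qquad t\ge jL,$$
and $\|F\|_{C^3}$ obeys the same bound with $t=T$. Prop. 2 now gives
$$\|Y_t\|_{\rm s}\le C\omega_{j+1}/\epsilon,\qquad jL\le t\le(j+1)L,$$
with $C$ independent of $L$. Apply Prop. 3 with tolerance $\epsilon^2/C$ and $R=4C_1$. This fixes $L$ and gives $\|Y_{jL}\|_{\rm w}\le\epsilon\omega_{j+1}=\omega_j$. The induction is complete.

Let $\mathsf e=\sup_{\|f\|_{C^3}\le1}(\pi_T^\mu-\pi_T^\nu)(f)$, so that $\mathsf e\le2$. Choose $f$ nearly optimal from a countable family. Then (28) at $j=0$ gives $\mathsf E^\mu(\omega_J\mathsf e)\le C_\mu$. Split according to whether $\omega_J\ge(8/7)^{J/2}$, and use (27) with $\mathsf P^\mu\le\bar a\mathsf P^\nu$. This gives
$$\mathsf E^\mu\mathsf e\le C_{\mu,\nu}(7/8)^{J/2}.$$
All filters are supported in a fixed compact set, so mollification gives $\mathsf W_1\le C\mathsf e^{1/3}$.

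Finally, let $\xi=\max_{u\le L}|Z_{T+u}-Z_T|$. By (2) and Bayes' formula, the distance between the filters grows by a factor of at most $Ce^{C\xi}$ on $[T,T+L]$. This factor has bounded conditional mean. Therefore
$$\mathsf E^\mu\sup_{JL\le t\le(J+1)L}\mathsf W_1(\pi_t^\mu,\pi_t^\nu)\le C_{\mu,\nu}(7/8)^{J/6}. \tag{29}$$

**Part 2.** Put $\rho=(\mu+\nu)/2$. By (29) and the Borel–Cantelli lemma, $\mathsf W_1(\pi_t^\mu,\pi_t^\rho)$ decays exponentially $\mathsf P^\mu$-a.s., at a rate independent of the priors. The same holds for $\mathsf W_1(\pi_t^\nu,\pi_t^\rho)$ under $\mathsf P^\nu$, and hence under $\mathsf P^\mu$ by part 1. The triangle inequality completes the proof. ∎

### H. Proof of Proposition 4

**Assumption 1.** Let $\mathcal G$ consist of the horizontal curves $\gamma^\xi(y)=(y,\xi)$ in $\Sigma$ and all their descendants $\gamma^\xi_w$. By domination, they have uniformly bounded slopes. The contraction in (A3) is the contraction of strong stable leaves. In view of (F2), three bounds remain.

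Gronwall's inequality and the implicit function theorem give $|g_a'|\ge e^{-C\bar r_a}$ and $[r_a']_\alpha\le Ce^{C\bar r_a}$. The first completes (A1). Interpolating the second with $|r_a'|\le C$ gives $[r_a']_{\alpha'}\le Ce^{\lambda\bar r_a}$ for small $\alpha'$. After decreasing $\alpha$, this completes (A2).

For the last bound in (A3), use linearizing coordinates near the origin. The passage time from $x_j$ is a constant multiple of $-\log|x_j|$, plus a regular term. Two orbits entering together at $x_j,x_j'$ therefore have positions and passage times that differ by $O(|x_j-x_j'|/|x_j|)$. By (F3), these quantities sum to $O(|y-y'|)$ over a return. This completes (A3).

**Regularity of priors.** Use the coordinates $(y,\xi,s)\mapsto\Phi_s\gamma^\xi(y)$ on a thin open flow box, with $0<s<r_{\min}$. Take a smooth $0\le\psi\le1$, supported in the box, with $\bar\mu(\psi)>0$. Put
$$\psi_t(x)=\psi(\Phi_tx)\exp\Big(-\int_0^t\psi(\Phi_ux)\,du\Big).$$
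Let $\mu$ have a Lipschitz density supported in $\mathcal U$. By (F4), $\mu=\int_0^\infty\psi_t\mu\,dt$ and $\mu(\psi_t)\le C_\mu e^{-ct}$. The image of $\psi_t\mu$ under $\Phi_t$ has a density $G_t\ge0$ in the box coordinates, with $\|G_t\|_{C^\alpha}\le C_\mu e^{Ct}$.

Let $n_t=\lceil C_2(1+t)\rceil$, where $C_2\ge1/\varsigma$. For fixed $(\xi,s)$, write
$$G_t=\sum_{|v|=n_t}\big(\inf_{I_v}G_t\big)1_{I_v}+\sum_{|v|>n_t}\big(\inf_{I_v}G_t-\inf_{I_{v^-}}G_t\big)1_{I_v}.$$
This represents $\mu$ as a positive mixture of the standard curves $(\gamma^\xi,v,s-t)$, on which $V^2\le e^{2\beta(t+\bar r_v)}$.

For large $C_2$, (4) shows that the second sum contributes at most $C_\mu e^{-t}$ to the $V^2$ moment. For large $C_3$, Lemma 1(2) gives the same bound for the terms of the first sum with $\bar r_v>C_3(1+t)$. The constants $C_2,C_3$ are independent of $\beta$ and $\mu$. The other terms contribute at most $C_\mu e^{-ct+2\beta(1+C_3)t}$. All three bounds are integrable in $t$ when $\beta$ is small. ∎
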